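\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newenvironment{proof}{\noindent{\bf Proof }}{\hfill$\bullet$\vspace{0.25cm}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathcal F}}
\def\one{{\bf 1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{\indent Proposition}
\newtheorem{rem}{\indent Remark}
\newtheorem{lem}{\indent Lemma}
\newtheorem{defin}{\indent Definition}

\title{Absolutely summable Gibbs measures at high temperature: uniqueness, perfect simulation and finite range approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every translation invariant, absolutely summable interaction on a finite alphabet has a high temperature phase. If $\sum_{B\ni0}\osc\Phi_B<1$, there is a unique translation invariant Gibbs measure. It is a factor of an independent field, and it is the $\bar d$-limit of its finite range approximations, with an explicit error. The weight $|B|$ of Dobrushin's condition is absent, and no rate of decay is assumed. The proof rests on a spectral gap estimate which does not depend on the number of spins in an interaction term. For uniqueness among all Gibbs measures, we show that the weight $|B|^{1/2}$ suffices and that no smaller power does, at any temperature. For Ising spins with coupling constants $J_B$, we give a perfect simulation algorithm for the measure and all its truncations. Its expected number of steps is bounded as soon as $\sup_i\sum_{B\ni i}|J_B|<\arctan\frac12$.
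\end{abstract}

\section{Introduction}

Gibbs measures are defined for every interaction $\Phi=(\Phi_B)$ such that the terms containing a given site are absolutely summable. Is this hypothesis enough for the system to have a single phase at high temperature? If so, can that phase be produced from independent random variables, and how far is it from the measures obtained by truncating the range?

Galves, L\"ocherbach and Orlandi (2010) studied the last two questions for Ising spins with $\Phi_B=J_B\prod_{i\in B}\sigma(i)$. They constructed a perfect sample of the measure on $\Z^d$, coupled with a sample of its truncation, when the $|J_B|$ are summable against the weight $(\diam B)^d$. For general interactions even the first question is a problem. The classical criterion of Dobrushin (1968), in the form given by Georgii (1988, Proposition 8.8), is
\begin{equation}\label{dob}
\sup_i\sum_{B\ni i}(|B|-1)\osc\Phi_B<2,
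\end{equation}
where $\osc$ is the maximum minus the minimum. An absolutely summable interaction may violate \eqref{dob} at every temperature.

We show that the weight $|B|-1$ can be removed altogether for translation invariant measures. Under the single condition $\sum_{B\ni0}\osc\Phi_B<1$, the translation invariant Gibbs measure is unique, is isomorphic to a Bernoulli shift, and is a Lipschitz function of the interaction for Ornstein's $\bar d$-distance. This is Theorem \ref{theo:main}. It follows from Theorem \ref{theo:gap}, by which the Glauber dynamics of any finite system has spectral gap at least $1-\sup_i\sum_{B\ni i}\osc\Phi_B$. In the setting of Galves et al.\ (2010), Theorem \ref{theo:perfect} gives coupled perfect simulation with no hypothesis on the diameter or the cardinality of the sets $B$.

The restriction to translation invariant measures in Theorem \ref{theo:main} is necessary. Theorem \ref{theo:half} shows that uniqueness among all Gibbs measures holds when $|B|-1$ is replaced by $\sqrt{|B|-1}$ in \eqref{dob}. It also exhibits a translation invariant interaction, summable against $|B|^\gamma$ for every $\gamma<1/2$, with several Gibbs measures at every temperature.

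This example explains the main difficulty. An argument which controls the worst boundary condition would prove too much. Convergent expansions are not available either, since Dobrushin and Martirosyan (1988) showed that high temperature analyticity fails in this space of interactions. We use an $L^2$ argument instead. In a random cluster representation, the sites not covered by any open set carry independent spins. We show that every centered observable is the projection of an orthogonal sum of fluctuations of these spins, and that the projection loses at most a fixed fraction of the norm.

Let us describe the earlier work. The various spaces of interactions are discussed in van Enter, Fern\'andez and Sokal (1993). Uniqueness without a cardinality weight is classical when the norm is computed from the coefficients of the interaction in lattice gas or spin product form; see Gallavotti and Miracle-Sol\'e (1968), Israel (1976) and Holley and Stroock (1976). These norms can exceed $\osc\Phi_B$ by a factor exponential in $|B|$, and they define different spaces (van Enter and Fern\'andez, 1989). For general terms the closest result we know is that of Barvinok (2024). He proves that the partition function has no complex zeros when the terms involve $k$ spins and their Lipschitz constants sum to at most a constant times $k^{-1/2}$ at each site. The positive half of Theorem \ref{theo:half} is a real, infinite volume counterpart of his theorem, with a related proof. To our knowledge, Theorems \ref{theo:main} and \ref{theo:gap} were not known with any positive constant in place of $1$.

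As for perfect simulation, De Santis and Lissandrelli (2012) optimized the algorithm of Galves et al.\ (2010), but still require $\sum_{B\ni i}|B||J_B|<\infty$. The codings of van den Berg and Steif (1999) and Spinka (2020), and the recursive sampler of Anand and Jerrum (2022), concern finite range models. Harel and Spinka (2022) treat infinite range models which are monotone. Our algorithm combines a decomposition in the spirit of Kalikow (1990), an expansion of correlations of the kind used by Holley and Stroock (1976), and a random order of the sites, as in the local algorithms of Nguyen and Onak (2008). The random cluster representation is that of Edwards and Sokal (1988). For pair interactions, its isolated vertices were used by Blanca, Caputo, Sinclair and Vigoda (2019). The cascade of majorities in our example goes back to Bramson and Kalikow (1993).

Section 2 contains the definitions and the statements. Section 3 proves the decomposition of observables and Theorem \ref{theo:gap}, from which Theorem \ref{theo:main} is derived in Section 4. The algorithm is described in Section 5 and analyzed in Section 6. Theorem \ref{theo:half} is proved in Section 7. Section 8 discusses exact sampling for general interactions and what remains open.

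\section{Definitions and main results}

Let $A$ be a finite alphabet and $V$ a finite or countable set of sites, usually $\Z^d$. We write $B\Subset V$ if $B$ is a finite nonempty subset of $V$. For $\sigma\in A^V$, we denote by $\sigma_{-i}$ the restriction of $\sigma$ to $V\setminus\{i\}$.

\begin{defin}
An interaction is a family $\Phi=\{\Phi_B,B\Subset V\}$ of functions $\Phi_B:A^B\to\R$ such that $\sum_{B\ni i}\osc\Phi_B<\infty$ for every $i$. We put
$$\|\Phi\|=\sup_{i\in V}\sum_{B\ni i,\ |B|\ge2}\osc\Phi_B .$$
For $V=\Z^d$, the truncation $\Phi^{[L]}$ keeps only the terms with $\diam B\le L$.
\end{defin}

One-site terms do not enter $\|\Phi\|$. The inverse temperature is absorbed in $\Phi$. Adding constants to the $\Phi_B$ has no effect, and in the next definition we normalize them by $\min\Phi_B=0$.

\begin{defin}
For $\Lambda\Subset V$ and $\zeta\in A^V$, let $\mu_\Lambda^\zeta$ be the probability measure on $A^\Lambda$ proportional to $\exp\sum_{B\cap\Lambda\ne\emptyset}\Phi_B(\sigma_\Lambda\zeta_{V\setminus\Lambda})$. A Gibbs measure for $\Phi$ is a probability measure on $A^V$ under which, for every $\Lambda\Subset V$, the conditional law of $\sigma_\Lambda$ given $\sigma_{V\setminus\Lambda}=\zeta_{V\setminus\Lambda}$ is $\mu^\zeta_\Lambda$.
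\end{defin}

The kernels $\mu_\Lambda^\zeta$ are continuous in $\zeta$. Hence Gibbs measures exist, and a translation invariant interaction has a translation invariant Gibbs measure. For two measures on $A^{\Z^d}$ we set
$$\bar d(\nu,\nu')=\inf_Q\sup_iQ(\sigma(i)\ne\sigma'(i)),$$
where $Q$ runs over the couplings of $\nu$ and $\nu'$.

\begin{defin}
Let $X=F(\Xi)$ have law $\mu$, where $(\Xi_j)_{j\in\Z^d}$ is i.i.d.\ and $F$ is measurable. If $F$ commutes with translations, $\mu$ is a factor of an i.i.d.\ field. If each $X(i)$ is almost surely computed after reading finitely many of the $\Xi_j$, then $F$ is a perfect sampling algorithm. A map with both properties is a finitary coding.
\end{defin}

Our main result is the following.

\begin{theo}\label{theo:main}
Let $\Phi$ be a translation invariant interaction on $\Z^d$ with $\|\Phi\|\le r<1$.
\begin{enumerate}
\item There is exactly one translation invariant Gibbs measure $\mu^\Phi$.
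\item The measure $\mu^\Phi$ is a factor of an i.i.d.\ field, and is isomorphic to a Bernoulli shift.
\item If $\Psi$ is translation invariant and $\|\Psi\|\le r$, then
$$\bar d(\mu^\Phi,\mu^\Psi)\le\frac1{4(1-r)}\sum_{B\ni0}\frac{\osc(\Phi_B-\Psi_B)}{\sqrt{|B|}} .$$
In particular, writing $\mu^{[L]}$ for the measure associated with $\Phi^{[L]}$,
$$\bar d(\mu^\Phi,\mu^{[L]})\le\frac1{4(1-r)}\sum_{B\ni0,\ \diam B>L}\frac{\osc\Phi_B}{\sqrt{|B|}} .$$
\end{enumerate}
\end{theo}

Thus for every translation invariant interaction $\Phi$ the conclusions hold for $\beta\Phi$ when $0\le\beta<1/\|\Phi\|$. The theorem comes from two finite volume inequalities which involve no geometry.

\begin{theo}\label{theo:gap}
Let $V$ be finite, let $\|\Phi\|\le r<1$, and let $\mu$ be the Gibbs measure.
\begin{enumerate}
\item For every $f:A^V\to\R$,
\begin{equation}\label{poincare}
\Var_\mu(f)\le\frac1{1-r}\sum_{i\in V}\mu\big(\Var_\mu(f\,|\,\sigma_{-i})\big).
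\end{equation}
\item For any family of functions $g_B:A^B\to\R$ and weights $w_B>0$, indexed by a collection of subsets of $V$,
\begin{equation}\label{shearer}
\Var_\mu\Big(\sum_Bg_B\Big)\le\frac1{1-r}\Big(\max_i\sum_{B\ni i}w_B\Big)\sum_B\frac{\Var_\mu(g_B)}{w_B}.
\end{equation}
\end{enumerate}
\end{theo}

Now take $A=\{-1,1\}$ and $\Phi_B=J_B\chi_B$, where $\chi_B(\sigma)=\prod_{i\in B}\sigma(i)$. Translation invariance is not assumed in the next theorem.

\begin{theo}\label{theo:perfect}
Assume that
$$\rho=\sup_{i\in\Z^d}\sum_{B\ni i}|J_B|<\arctan\tfrac12,$$
and put $\theta=\tan\rho$.
\begin{enumerate}
\item The Gibbs measure is unique, and the procedure of Section \ref{sec:algo} is a perfect sampling algorithm for it. The number $N^{(i)}_{STOP}$ of steps used to compute $X(i)$ satisfies
$$\sup_iE\big(N^{(i)}_{STOP}\big)\le\frac1{1-2\theta}.$$
If $J$ is translation invariant, the algorithm is a finitary coding.
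\item The same random variables give perfect samples $X^{[L]}$ of all the truncated measures, and for every $i$ and $L$,
$$P\big(X(i)\ne X^{[L']}(i)\mbox{ for some }L'\ge L\big)\le\frac{1+\theta^2}{1-2\theta}\,\sup_j\sum_{B\ni j,\ \diam B>L}|J_B| .$$
\end{enumerate}
\end{theo}

\begin{rem}
As in Galves et al.\ (2010), a step consists of selecting a site in a finite set by means of exponential clocks, making a random draw at that site, and updating the set. The number of spins that have to be computed is at most $N^{(i)}_{STOP}$. The number of clocks compared is almost surely finite, but we do not claim that its mean is finite. The uniqueness statement in item 1 is contained in Holley and Stroock (1976).
\end{rem}

The last theorem determines the power of $|B|$ that is needed in \eqref{dob}.

\begin{theo}\label{theo:half}
\begin{enumerate}
\item An interaction on a countable set has a unique Gibbs measure if
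$$\kappa(\Phi):=\sup_i\sum_{B\ni i}\sqrt{|B|-1}\,\osc\Phi_B<2 .$$
\item For every $d\ge1$ there is a translation invariant interaction on $\{-1,1\}^{\Z^d}$ such that
$$\sum_{B\ni0}|B|^\gamma\osc\Phi_B<\infty\quad\mbox{for all }\gamma<1/2,$$
and $\beta\Phi$ has more than one Gibbs measure for every $\beta>0$.
\end{enumerate}
\end{theo}

\begin{rem}
By Theorem \ref{theo:main}, the interaction of item 2 breaks translation symmetry at all sufficiently high temperatures.
\end{rem}

\section{Glauber dynamics and a decomposition of observables}

In this section $V=\{1,\dots,n\}$ and $\|\Phi\|\le r<1$. The heat bath Glauber dynamics has generator
$${\cal G}f=\sum_{i\in V}\big[\mu(f\,|\,\sigma_{-i})-f\big].$$
It is reversible for $\mu$, and \eqref{poincare} says that its spectral gap is at least $1-r$.

Normalize $\min\Phi_B=0$, and let $\pi_i$ be the probability measure on $A$ proportional to $e^{\Phi_{\{i\}}}$. Sample $\sigma$ from $\mu$. Given $\sigma$, declare each set $B$ with $|B|\ge2$ open, independently, with probability
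$$p_B(\sigma)=1-e^{-\Phi_B(\sigma)}\le\osc\Phi_B .$$
Let $\eta_B$ be the indicator that $B$ is open. The law of $(\sigma,\eta)$ is proportional to
\begin{equation}\label{ES}
\prod_{i\in V}\pi_i(\sigma(i))\prod_{B:\,\eta_B=1}\big(e^{\Phi_B(\sigma)}-1\big).
\end{equation}
We write $E$ for expectation under this law. A site is {\it free} if it belongs to no open set. By \eqref{ES}, on the event that $i$ is free, the law of $\sigma(i)$ given $(\eta,\sigma_{-i})$ is $\pi_i$.

\begin{theo}\label{theo:dec}
For every $f:A^V\to\R$ there are functions $Y_1,\dots,Y_n$ of $(\sigma,\eta)$ such that
\begin{enumerate}
\item $E(Y_i\,|\,\eta,\sigma_{-i})=0$ for all $i$, and $E(Y_iY_j)=0$ for $i\ne j$;
\item $f-\mu(f)=E\big(\sum_iY_i\,|\,\sigma\big)$;
\item $\sum_iE(Y_i^2)\le\Var_\mu(f)/(1-r)$.
\end{enumerate}
\end{theo}

\begin{proof}
Let ${\cal A}$ be the vector space of families $a=(a_1,\dots,a_n)$, where $a_i$ is a function of $\sigma(1),\dots,\sigma(i)$ whose $\pi_i$-average in the last variable is identically zero. Its dimension is
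$$\sum_{i=1}^n|A|^{i-1}(|A|-1)=|A|^n-1 .$$
For $a\in{\cal A}$ put
$$Y_i=a_i(\sigma)\one_{\{i\text{ is free}\}},\qquad Y_B=\sum_{i\in B}Y_i,\qquad Y=Y_V .$$
The observation following \eqref{ES} gives $E(Y_i\,|\,\eta,\sigma_{-i})=0$. If $i<j$, then $Y_i$ is a function of $(\eta,\sigma_{-j})$, so $E(Y_iY_j)=0$. Thus item 1 holds for every $a\in{\cal A}$.

Given $\sigma$, the variables $\eta_B$ are independent. The Efron--Stein inequality yields
$$\Var(Y\,|\,\sigma)\le\sum_{|B|\ge2}p_B(1-p_B)\,E\big((Y|_{\eta_B=0}-Y|_{\eta_B=1})^2\,\big|\,\sigma\big).$$
Opening $B$ sets $Y_i$ to zero for $i\in B$ and leaves the other $Y_i$ unchanged. The difference inside the square is therefore $Y_B|_{\eta_B=0}$. Since $Y_B$ vanishes when $\eta_B=1$, the term indexed by $B$ equals $p_BE(Y_B^2\,|\,\sigma)$. We bound $p_B$ by $\osc\Phi_B$, take expectations, and use orthogonality:
\begin{equation}\label{key}
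E\big(\Var(Y\,|\,\sigma)\big)\le\sum_{|B|\ge2}\osc\Phi_B\sum_{i\in B}E(Y_i^2)\le r\sum_iE(Y_i^2).
\end{equation}
As $E(Y^2)=\sum_iE(Y_i^2)$, it follows that
\begin{equation}\label{lower}
E\big(E(Y\,|\,\sigma)^2\big)\ge(1-r)\sum_iE(Y_i^2).
\end{equation}

Every configuration has positive probability, and given any configuration each site is free with positive probability. Hence the right side of \eqref{lower} vanishes only for $a=0$, and the linear map $a\mapsto E(Y\,|\,\sigma)$ is injective. It takes values in the space of functions with $\mu$-mean zero, which also has dimension $|A|^n-1$. The map is therefore onto. This gives item 2, and \eqref{lower} gives item 3.
\end{proof}

\noindent{\bf Proof of Theorem \ref{theo:gap}.}
Decompose $f$ as in Theorem \ref{theo:dec}. Since $Y_i$ is orthogonal to the functions of $\sigma_{-i}$,
\begin{align*}
\Var_\mu(f)&=\sum_iE\big(Y_i\,[f-\mu(f\,|\,\sigma_{-i})]\big)\\
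&\le\Big(\frac{\Var_\mu(f)}{1-r}\Big)^{1/2}\Big(\sum_i\mu\big(\Var_\mu(f\,|\,\sigma_{-i})\big)\Big)^{1/2}.
\end{align*}
This is \eqref{poincare}. Next let $f=\sum_Bg_B$. For $i\notin B$ the variable $Y_i$ is orthogonal to $g_B$. Hence
$$\Var_\mu(f)=\sum_BE\big(Y_B\,[g_B-\mu(g_B)]\big)\le\Big(\sum_Bw_B\sum_{i\in B}E(Y_i^2)\Big)^{1/2}\Big(\sum_B\frac{\Var_\mu(g_B)}{w_B}\Big)^{1/2},$$
and item 3 of Theorem \ref{theo:dec} gives \eqref{shearer}.
\hfill$\bullet$

\section{Proof of Theorem \ref{theo:main}}

For a finite set $\Lambda$, let $W_\Lambda(\nu,\nu')$ be the minimum, over couplings of the marginals on $\Lambda$, of the expected proportion of sites of $\Lambda$ at which the two configurations differ. It satisfies the triangle inequality and is convex in each argument.

\begin{lem}\label{lem:W}
Let $\mu_0$ and $\mu_1$ be the Gibbs measures of two interactions $\Phi,\Psi$ on a finite set $\Lambda$, with $\|\Phi\|,\|\Psi\|\le r<1$. Put $D_i=\sum_{B\ni i}|B|^{-1/2}\osc(\Psi_B-\Phi_B)$. Then
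$$W_\Lambda(\mu_0,\mu_1)\le\frac1{4(1-r)}\Big(\max_iD_i\cdot\frac1{|\Lambda|}\sum_iD_i\Big)^{1/2}.$$
\end{lem}

\begin{proof}
Let $\mu_t$ be the Gibbs measure of $(1-t)\Phi+t\Psi$, whose norm is at most $r$. Put $g_B=\Psi_B-\Phi_B$ and $g=\sum_Bg_B$, omitting constant terms. Let $f$ be $1$-Lipschitz for the Hamming distance. By \eqref{poincare},
$$\Var_{\mu_t}(f)\le\frac{|\Lambda|}{4(1-r)} .$$
We apply \eqref{shearer} with $w_B=|B|^{-1/2}\osc g_B$. Since $\Var_{\mu_t}(g_B)\le(\osc g_B)^2/4$ and $\sum_B|B|^{1/2}\osc g_B=\sum_iD_i$, we get
$$\Var_{\mu_t}(g)\le\frac{\max_iD_i\cdot\sum_iD_i}{4(1-r)} .$$
Now $\mu_1(f)-\mu_0(f)=\int_0^1\Cov_{\mu_t}(f,g)\,dt$. The Cauchy--Schwarz inequality and Kantorovich duality finish the proof.
\end{proof}

From now on $\Lambda$ runs through cubes increasing to $\Z^d$. For translation invariant measures,
\begin{equation}\label{dbarW}
\bar d(\nu,\nu')\le\liminf_\Lambda W_\Lambda(\nu,\nu').
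\end{equation}
To see this, extend an optimal coupling on $\Lambda$ to a coupling of $\nu$ and $\nu'$, average its translates over $\Lambda$, and take a weak limit point. We denote by $\mu_\Lambda^\Phi$ the Gibbs measure on $A^\Lambda$ defined by the terms with $B\subset\Lambda$.

\medskip\noindent{\bf Proof of item 1.}
The measure $\mu^\zeta_\Lambda$ corresponds to the interaction on $\Lambda$ with terms $\sum_{B:\,B\cap\Lambda=C}\Phi_B(\,\cdot\,\zeta_{B\setminus\Lambda})$, $C\Subset\Lambda$. Its norm is at most $r$. When it is compared with the interaction defining $\mu_\Lambda^\Phi$,
$$D_i\le\sum_{B\ni i,\ B\not\subset\Lambda}\osc\Phi_B\le r .$$
By summability and translation invariance, the average of the middle term over $i\in\Lambda$ tends to zero. Lemma \ref{lem:W} gives $\sup_\zeta W_\Lambda(\mu^\zeta_\Lambda,\mu^\Phi_\Lambda)\to0$. By convexity,
\begin{equation}\label{allgibbs}
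W_\Lambda(\nu,\mu^\Phi_\Lambda)\to0\quad\mbox{for every Gibbs measure }\nu .
\end{equation}
In view of \eqref{dbarW}, two translation invariant Gibbs measures are at $\bar d$-distance zero, so they coincide.

\medskip\noindent{\bf Proof of item 2.}
We use two facts of Ornstein theory for $\Z^d$ (Ornstein and Weiss, 1987). A translation invariant field on a finite alphabet is a factor of an i.i.d.\ field if and only if it is isomorphic to a Bernoulli shift. The class of such fields is closed for $\bar d$.

Give the sites independent uniform labels and fix $M$. Map each site $i$ to the site with the smallest label in $i+[-M,M]^d$. The fibers of this map partition $\Z^d$ into finite cells. Call $B$ {\it split} if it is not contained in one cell. If the smallest label in the union of the cubes $i+[-M,M]^d$, $i\in B$, lies in their intersection, then $B$ is not split. By dominated convergence,
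$$\alpha_M:=\sum_{B\ni0}\osc\Phi_B\,P(B\mbox{ is split})\to0\qquad(M\to\infty).$$
In each cell $C$ take an independent sample of $\mu^\Phi_C$, using a fresh uniform variable at the lexicographically first site of $C$. The law $\nu_M$ of the resulting configuration is a factor of an i.i.d.\ field.

Given the partition, this configuration is Gibbs for the interaction obtained by deleting the split sets. We argue as in item 1, now with
$$D_i\le\sum_{B\ni i}\osc\Phi_B\,\one_{\{B\not\subset\Lambda\text{ or }B\text{ is split}\}}\le r .$$
Averaging over the partition with Jensen's inequality, and using \eqref{dbarW} and \eqref{allgibbs}, we obtain
$$\bar d(\nu_M,\mu^\Phi)\le\frac{\sqrt{r\alpha_M}}{4(1-r)} .$$
So $\mu^\Phi$ is a $\bar d$-limit of factors of i.i.d.\ fields.

\medskip\noindent{\bf Proof of item 3.}
Apply Lemma \ref{lem:W} to $\mu^\Phi_\Lambda$ and $\mu^\Psi_\Lambda$. Each $D_i$ is at most $\sum_{B\ni0}|B|^{-1/2}\osc(\Phi_B-\Psi_B)$. The bound follows from \eqref{allgibbs} and \eqref{dbarW}.
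\hfill$\bullet$

\section{Perfect simulation and coupling}\label{sec:algo}

In this section and the next we work under the hypothesis of Theorem \ref{theo:perfect}. The sites are put in a random order. Each spin will be, up to a sign, a product of spins which precede it. A product of $m$ spins can be used only when all of them precede the site, and for a given set this has probability $1/(m+1)$. This compensation is what removes the weight $|B|$.

\subsection{Backward sketch procedure}

Put $h_j=\sum_{B\ni j}J_B\chi_{B\setminus\{j\}}$. Under any Gibbs measure, the mean of $\sigma(j)$ given $\sigma_{-j}$ is $\tanh h_j$. Write $\tanh x=\sum_{m\ge1}t_mx^m$, so that $\sum_m|t_m|x^m=\tan x$ for $|x|<\pi/2$.

A {\it draw at $j$} selects an ordered tuple $(B_1,\dots,B_m)$ of sets containing $j$, of arbitrary length $m\geq1$, with probability $|t_mJ_{B_1}\cdots J_{B_m}|$. These probabilities add up to $\tan(\sum_{B\ni j}|J_B|)\le\theta$. With the remaining probability the draw {\it fails}. A successful draw returns the sign $\epsilon$ of $t_mJ_{B_1}\cdots J_{B_m}$ and the symmetric difference
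$$R=(B_1\setminus\{j\})\triangle\cdots\triangle(B_m\setminus\{j\}).$$
Expanding the power series gives, for every $\sigma$,
\begin{equation}\label{draw}
\tanh h_j(\sigma)=E\big(\epsilon\,\chi_R(\sigma)\,;\mbox{ the draw succeeds}\big).
\end{equation}

To each site $k$ attach $\Xi_k=(\tau_k,\xi_k,U_1(k),U_2(k),\dots)$. The {\it clock} $\tau_k$ is exponential with mean one, $\xi_k$ is a fair sign, and the $U_n(k)$ are uniform on $[0,1]$. All these variables are independent. For each $j$ we fix a way of making a draw at $j$ from one uniform variable, and we make these choices equivariant if $J$ is translation invariant.

The {\it chain of $k$} starts from $(\epsilon_0,T_0)=(1,\{k\})$. It stops at the first $n$ such that
\begin{equation}\label{stop}
\tau_j>\tau_k\quad\mbox{for all }j\in T_n,
\end{equation}
which includes the case $T_n=\emptyset$. If \eqref{stop} does not hold, the {\it pivot} $j$ of $T_n$ is $k$ when $k\in T_n$, and otherwise is the site of $T_n$ with the smallest clock. We make a draw at $j$ using $U_{n+1}(k)$, and set
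\begin{equation}\label{step}
(\epsilon_{n+1},T_{n+1})=\begin{cases}\big(\epsilon\,\epsilon_n,\ (T_n\setminus\{j\})\triangle R\big)&\mbox{if the draw returns }(\epsilon,R),\\ (\xi_k,\emptyset)&\mbox{if it fails.}\end{cases}
\end{equation}
Since $\theta<1$, the chain stops almost surely. Denote its final state by $(\epsilon(k),T(k))$.

A {\it line of descent} of length $n$ is a sequence $i_0,\dots,i_n$ with $i_{l+1}\in T(i_l)$ for all $l<n$. The clocks increase strictly along it. Let $C^{(i)}$ be the set of endpoints of the lines of descent starting at $i$, including $i$ itself.

\begin{prop}\label{prop:size}
For every $i$, we have $E|C^{(i)}|\le(1-\theta)/(1-2\theta)$.
\end{prop}

The proof is given in Section \ref{sec:proofperfect}.

\subsection{Algorithms}

The first algorithm finds $C^{(i)}$, and the second assigns the spins. The counter $N^{(i)}_{STOP}$ records the total number of draws.

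\medskip\noindent\underline{{\bf Algorithm 1} Backward sketch procedure}
\begin{enumerate}
\item {\it Input:} $i$. {\it Output:} $C^{(i)}$, $(\epsilon(k),T(k))_{k\in C^{(i)}}$, $N^{(i)}_{STOP}$
\item $Q\leftarrow\{i\}$, $C^{(i)}\leftarrow\emptyset$, $N^{(i)}_{STOP}\leftarrow0$
\item WHILE $Q\ne\emptyset$
\item \quad $k\leftarrow$ the site of $Q$ with the smallest clock
\item \quad Run the chain of $k$ by \eqref{step} until \eqref{stop} holds, and store $(\epsilon(k),T(k))$
\item \quad Add the number of draws just made to $N^{(i)}_{STOP}$
\item \quad $C^{(i)}\leftarrow C^{(i)}\cup\{k\}$, $Q\leftarrow(Q\setminus\{k\})\cup T(k)$
\item ENDWHILE
\end{enumerate}

\noindent\underline{{\bf Algorithm 2} Forward spin assignment procedure}
\begin{enumerate}
\item {\it Input:} the output of Algorithm 1. {\it Output:} $X(i)$
\item FOR $k\in C^{(i)}$, in decreasing order of the clocks
\item \quad $X(k)\leftarrow\epsilon(k)\prod_{j\in T(k)}X(j)$
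\item ENDFOR
\end{enumerate}

The pair $(\epsilon(k),T(k))$ does not depend on the input $i$. Hence the outputs for the different sites form a single configuration $X$.

Call a draw {\it $L$-long} if it selects a tuple containing a set of diameter greater than $L$. Treating $L$-long draws as failures gives exactly the draws of the truncated interaction. We define $X^{[L]}$ by running the algorithms with this convention and the same variables $\Xi$.

\section{Proof of Theorem \ref{theo:perfect}}\label{sec:proofperfect}

We begin by bounding the mean size of $T(k)$, conditionally on what the earlier generations have revealed.

\begin{lem}\label{lem:children}
Fix $s\ge0$, a set $D\subset\Z^d$ and a site $k\notin D$. Suppose that the clocks in $D$ are distinct fixed numbers in $[0,s]$, that the variables $\tau_j-s$, $j\notin D$, are independent exponentials of mean one, and that the $U_n(k)$ are independent uniforms, independent of the clocks. Then
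$$E|T(k)|\le\frac\theta{1-\theta}.$$
\end{lem}

\begin{proof}
Consider the {\it unstopped} chain of $k$, which ignores \eqref{stop} and follows \eqref{step} until the set is empty. It does not depend on $\tau_k$. The number $M$ of its successful draws satisfies $E(M)\le\sum_{n\ge1}\theta^n$.

Only sites $j\notin D\cup\{k\}$ can belong to $T(k)$. Fix such a site. For $t>s$, let $T^t$ be the value of $T(k)$ when $\tau_k$ is replaced by $t$. Let $T^{t,j}$ be its value when, in addition, $\tau_j$ is replaced by $+\infty$. A clock larger than $t$ affects the stopped chain only through the fact that it is larger than $t$. Hence $j\in T^t$ if and only if $\tau_j>t$ and $j\in T^{t,j}$. The family $(T^{t,j})_t$ is independent of $\tau_j$, so
\begin{align*}
P(j\in T(k))&=\int_s^\infty e^{-(t-s)}P(j\in T^t)\,dt\ \le\ \int_s^\infty P(j\in T^t)\,dt\\
&=\int_s^\infty e^{-(t-s)}P(j\in T^{t,j})\,dt\ =\ P\big(j\in T^{\tau_j,j}\big).
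\end{align*}

Suppose that $j\in T^{\tau_j,j}$. In the run which defines this set, every pivot is either $k$ or a site whose clock is smaller than $\tau_j$. Restoring the true value of the clock at $j$ changes none of these pivots. Therefore $T^{\tau_j,j}$ is the set $T_n$ of the unstopped chain for some $1\le n\le M$. It does not contain $k$, and its sites other than $j$ have clocks larger than $\tau_j$. So $j$ is the pivot of $T_n$. As each $T_n$ has at most one pivot, at most $M$ sites $j$ satisfy $j\in T^{\tau_j,j}$. Summing over $j$ gives $E|T(k)|\le E(M)$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:size}.}
Put $m=\theta/(1-\theta)<1$. Let $Z_n$ be the number of lines of descent of length $n$ starting at $i$. Lemma \ref{lem:children} with $s=0$ and $D=\emptyset$ gives $E(Z_1)\le m$.

For $n\ge1$ fix sites $i=i_0,\dots,i_n$. Condition on $s=\tau_{i_{n-1}}$, on the set $D=\{j:\tau_j\le s\}$ and on $(\Xi_j)_{j\in D}$. These data determine $T(j)$ for every $j\in D$. Since clocks increase along lines of descent, they determine whether $i_0,\dots,i_n$ is such a line. If it is, then $i_n\notin D$, and by lack of memory Lemma \ref{lem:children} applies with $k=i_n$. Summing over the sequences gives $E(Z_{n+1})\le mE(Z_n)$. Hence $E|C^{(i)}|\le1/(1-m)$.
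\hfill$\bullet$

\medskip\noindent{\bf Proof of item 1.}
Whether $k\in C^{(i)}$ does not depend on the variables $U_n(k)$. Given all the other variables, the chain of $k$ makes on average at most $1/(1-\theta)$ draws. Together with Proposition \ref{prop:size} this gives $E(N^{(i)}_{STOP})\le1/(1-2\theta)$. Each draw involves finite sets, so almost surely only finitely many $\Xi_j$ are read. Equivariance in the translation invariant case is clear from the construction.

It remains to identify the law of $X$. Fix $\Lambda\Subset\Z^d$ and $\zeta$. Define $X^{\Lambda,\zeta}$ by the same procedure, after setting $\tau_j=+\infty$ and $X^{\Lambda,\zeta}(j)=\zeta(j)$ for $j\notin\Lambda$. No chain is run from these sites. We claim that the restriction of $X^{\Lambda,\zeta}$ to $\Lambda$ has law $\mu^\zeta_\Lambda$.

Condition on the clocks and fix $k\in\Lambda$. Fix also values $\sigma(j)$ for the sites with $\tau_j>\tau_k$, equal to $\zeta(j)$ outside $\Lambda$. Let $u(T)$ be the conditional mean of $\chi_T$ under $\mu_\Lambda^\zeta$, given these values. If $T$ satisfies \eqref{stop}, then $u(T)=\chi_T(\sigma)$. Otherwise its pivot $j$ has $\tau_j\le\tau_k$, so $j$ belongs to $\Lambda$ and its spin has not been fixed. Inside the conditional mean we may then replace $\sigma(j)$ by $\tanh h_j$, and \eqref{draw} gives
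$$u(T)=E\big(\epsilon\,u((T\setminus\{j\})\triangle R)\,;\mbox{ the draw succeeds}\big).$$
Since $E(\xi_k)=0$, the sequence $\epsilon_nu(T_n)$ is a bounded martingale up to the time \eqref{stop}. Thus
$$E\big(\epsilon(k)\chi_{T(k)}(\sigma)\big)=u(\{k\}).$$
Given the clocks, the chains of different sites are independent. So each spin, in decreasing order of the clocks, is assigned with its correct conditional law given the preceding ones. This proves the claim.

As soon as $\Lambda$ contains all the sets met in the computation of $X(i)$, we have $X^{\Lambda,\zeta}(i)=X(i)$ for every $\zeta$. Hence, for every cylinder function $f$,
$$\sup_\zeta\big|\mu^\zeta_\Lambda(f)-E(f(X))\big|\to0\qquad(\Lambda\uparrow\Z^d).$$
Every Gibbs measure is therefore equal to the law of $X$.

\medskip\noindent{\bf Proof of item 2.}
Item 1 applies to each truncated interaction. Put $\delta_L=\sup_j\sum_{B\ni j,\,\diam B>L}|J_B|$. The derivative of $\tan$ on $[0,\rho]$ is at most $1+\theta^2$, so a draw is $L$-long with probability at most $(1+\theta^2)\delta_L$. Counting as in item 1, the expected number of $L$-long draws in the computation of $X(i)$ is at most $(1+\theta^2)\delta_L/(1-2\theta)$. If there is none, the computation of $X^{[L']}(i)$ is identical to that of $X(i)$ for every $L'\ge L$.
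\hfill$\bullet$

\section{Proof of Theorem \ref{theo:half}}

\subsection{Uniqueness}

Fix $\kappa<2$. Let ${\cal C}$ be the class of all interactions $\Psi$, on any subset of the given countable set, with $\kappa(\Psi)\le\kappa$. Let $\delta$ be the supremum of
\begin{equation}\label{odds}
\log\frac{\nu(\sigma(i)=a)}{\nu(\sigma(i)=b)}-\log\frac{\nu'(\sigma(i)=a)}{\nu'(\sigma(i)=b)}
\end{equation}
over $\Psi\in{\cal C}$, Gibbs measures $\nu,\nu'$ for $\Psi$, sites $i$ and letters $a,b$.

Fix such data. For $B\ni i$ let $g_B=\Psi_B(a,\cdot)-\Psi_B(b,\cdot)$, where the first argument is the spin at $i$. This is a function of $|B|-1$ spins, and $\osc g_B\le2\osc\Psi_B$. Put $g=\sum_{B\ni i}g_B$. For $0\le t\le1$, let $\nu_t$ be the probability measure on the spins other than $i$ which is proportional to $e^{tg}\,\nu(\,\cdot\,|\,\sigma(i)=b)$. Define $\nu'_t$ likewise. The Gibbs property at $i$ gives
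\begin{equation}\label{interp}
\log\frac{\nu(\sigma(i)=a)}{\nu(\sigma(i)=b)}=\log\nu_0(e^g)=\int_0^1\nu_t(g)\,dt .
\end{equation}
Since $\osc g\le2\kappa$, we see that $\delta$ is finite. Moreover, $\nu_t$ and $\nu_t'$ are Gibbs measures for the same interaction, with terms
$$\Psi_C+(1-t)\Psi_{C\cup\{i\}}(b,\cdot)+t\Psi_{C\cup\{i\}}(a,\cdot),\qquad i\notin C,$$
and this interaction belongs to ${\cal C}$. The case $t=0$ shows that ${\cal C}$ is stable under conditioning on finitely many spins.

Take two Gibbs measures of an interaction in ${\cal C}$, and condition both on the same values of finitely many spins. The logarithm of the ratio of their marginals at any other site has oscillation at most $\delta$. By Hoeffding's lemma, the relative entropy of these marginals is at most $\delta^2/8$. By the chain rule, the relative entropy of the marginals of the two Gibbs measures on $m$ sites is at most $m\delta^2/8$. By Pinsker's inequality, their total variation distance is at most $\delta\sqrt m/4$. Applying this to $\nu_t$ and $\nu_t'$, we obtain
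$$|\nu_t(g)-\nu'_t(g)|\le\sum_{B\ni i}2\osc\Psi_B\,\frac{\delta\sqrt{|B|-1}}4\le\frac{\kappa\delta}2 .$$
Now \eqref{odds} and \eqref{interp} give $\delta\le\kappa\delta/2$, so $\delta=0$. By the total variation bound, any two Gibbs measures have the same finite dimensional marginals. This proves item 1.
\hfill$\bullet$

\subsection{Non-uniqueness at every temperature}

It suffices to treat $d=1$, since one can place independent copies on parallel lines. The interaction has levels $n\ge2$. A term of level $n$ reads an address and a sign from a few large majorities, and applies a very weak field of that sign at that address. If many translates of the term read the same site as their address, their fields add up. The resulting bias then writes addresses for the terms of level $n-1$.

\medskip\noindent{\bf Types.}
For $n\ge2$, say that $y\in\Z$ has {\it type $n$} in $\sigma$ if
$$\sigma(y-1)=\sigma(y+1)=\sigma(y+n+2)=-1,\qquad\sigma(y+2)=\dots=\sigma(y+n+1)=1 .$$
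These $n+3$ sites form the {\it frame} of $y$, and $[y-1,y+n+2]$ is its {\it window}. A site has at most one type, which does not depend on its own spin.

A typed site $y$ cannot belong to the frame of a typed site $y'$. Indeed, both neighbors of $y$ are $-1$, while every site of that frame except $y'-1$ has a neighbor equal to $1$. The case $y=y'-1$ is excluded because $\sigma(y+2)=1$ and $\sigma(y'+1)=-1$. So flipping a typed spin destroys no type. Applying this to the reverse flip shows that it creates none. Put
$$\omega^n_y(\sigma)=\sigma(y)\one_{\{y\text{ has type }n\}} .$$
If $y$ has type $n$, flipping $\sigma(y)$ changes the sign of $\omega_y^n$ and changes no other variable $\omega^m_z$.

\medskip\noindent{\bf The interaction.}
For $n\ge2$ set
$$q_n=2n^2,\qquad K_n=2^{q_n},\qquad\varepsilon_n=2^{-n^2+n^{3/2}} .$$
Starting from $V_2=\{0\}$, define recursively
$$P_n=\diam V_n+n+6,\qquad V_{n+1}=\{y+uP_n:\ y\in V_n,\ 1\le u\le(q_n+1)K_n^2\}.$$
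Different pairs $(y,u)$ give different points. Also $\min V_{n+1}=\max V_n+n+6$ and $|V_n|=2^{O(n^3)}$.

For $x\in\Z$ and $0\le l\le q_n$, define the {\it register}
$$R_{n,x,l}=\{x+jK_nP_n:\ lK_n<j\le(l+1)K_n\}.$$
Its {\it value} $m_{n,x,l}$ is the point of $[-1,1]$ closest to $K_n^{-1/2}\sum_{z\in R_{n,x,l}}\omega_z^{n+1}$. Identify each integer $0\le a<K_n$ with a sequence of signs $(a_1,\dots,a_{q_n})$ through its binary expansion. The terms of the interaction are
\begin{equation}\label{term}
\varphi_{n,x}=\frac{\varepsilon_n}{K_n}\,m_{n,x,0}\sum_{a=0}^{K_n-1}\omega^n_{x+aP_n}\prod_{l=1}^{q_n}\big(a_l\,m_{n,x,l}\big)_+,\qquad n\ge2,\ x\in\Z .
\end{equation}
At most one $a$ contributes to the sum. Thus $|\varphi_{n,x}|\le\varepsilon_n/K_n$, and $\varphi_{n,x}$ is $(\varepsilon_n/K_n)$-Lipschitz in the value of each register. It depends on at most $s_n=(n+5)(q_n+2)K_n$ spins. For $0\le\gamma<1/2$,
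$$\sum_{B\ni0}|B|^\gamma\osc\Phi_B\le\sum_n\frac{2\varepsilon_ns_n^{1+\gamma}}{K_n}<\infty,$$
because $K_n^\gamma\varepsilon_n=2^{(2\gamma-1)n^2+n^{3/2}}$.

\medskip\noindent{\bf The events $G_n$.}
Call {\it active} the registers $R_{n,y-aP_n,l}$ with $y\in V_n$, $0\le a<K_n$ and $0\le l\le q_n$. Writing $u=jK_n-a$ shows that they partition $V_{n+1}$. Choose a sign $s(0)$. Given signs $s(y)$ on $V_n$, assign to $R_{n,y-aP_n,l}$, and to each of its points, the sign $s(y)$ if $l=0$ and the sign $a_l$ if $l\ge1$. Let $G_n$ be the event that the value of every active register of level $n$ equals its sign. Let $\F_n$ be generated by the spins in $[\min V_{n+1}-1,\infty)$. Then $G_m\in\F_n$ for all $m\ge n$.

Each $G_n$ is nonempty. To see this, select the point $x+jK_nP_n$ of an active register $R_{n,x,l}$ when $x\equiv j$ modulo $n+5$. Two selected points with the same $j$ differ by a nonzero multiple of $n+5$. Two with different $j$ are at distance at least $P_n-\diam V_n=n+6$. So their windows of type $n+1$ are disjoint. Write a frame of type $n+1$ at each selected point $z$, put $\sigma(z)=s(z)$, and set all remaining spins to $-1$. The sites of type $n+1$ are then exactly the selected points. Each active register contains at least $\lfloor K_n/(n+5)\rfloor\ge\sqrt{K_n}$ of them, so $G_n$ holds.

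\begin{lem}\label{lem:cascade}
Let $\beta>0$ and let $\nu$ be a Gibbs measure for $\beta\Phi$. There is a summable sequence $(\delta_n)$ such that, for all large $n$,
$$\nu(G_{n-1}^c\,|\,\F_n)\le\delta_n\quad\mbox{almost surely on }G_n .$$
\end{lem}

\begin{proof}
Suppose that $G_n$ holds and that $y\in V_n$ has type $n$. The mean of $\sigma(y)$ given $\sigma_{-y}$ is $\tanh(\beta h)$, where $2h$ is the change in the sum of the terms \eqref{term} when $\sigma(y)$ goes from $-1$ to $1$. Only the terms involving $\omega^n_y$ change.

Each of the $K_n$ terms $\varphi_{n,y-aP_n}$ contributes $s(y)\varepsilon_n/K_n$ to $h$. The other terms are those of level $n-1$ which have $y$ in a register. There are $(q_{n-1}+1)K_{n-1}$ of them, and their total contribution is at most
$$(q_{n-1}+1)\,\varepsilon_{n-1}K_{n-1}^{-1/2}=o(\varepsilon_n)$$
in absolute value. Hence $s(y)h\ge\varepsilon_n/2$ for large $n$.

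All one-site conditional probabilities of $\nu$ are at least some $c=c(\beta)>0$. The type $n$ window of any $y\in V_n$ lies to the left of the sites generating $\F_n$. Consequently, on $G_n$,
$$\nu\big(s(y)\omega_y^n\,\big|\,\mbox{spins outside the window of }y\big)\ge v_n:=c^{n+3}\tanh(\beta\varepsilon_n/2).$$
Since $\varepsilon_n\sqrt{K_{n-1}}=2^{n^{3/2}-2n+1}$, we have $v_n\sqrt{K_{n-1}}\ge2^n+1$ for large $n$.

Let $R\subset V_n$ be an active register of level $n-1$. Its $K_{n-1}$ points have the same sign $s$, and their type $n$ windows are disjoint. On $G_n$, the Azuma--Hoeffding inequality gives
$$\nu\Big(s\sum_{y\in R}\omega^n_y<\sqrt{K_{n-1}}\,\Big|\,\F_n\Big)\le\exp\Big(-\tfrac12\big(v_n\sqrt{K_{n-1}}-1\big)^2\Big)\le e^{-4^n/2}.$$
A union bound proves the lemma with $\delta_n=|V_n|e^{-4^n/2}$.
\end{proof}

\noindent{\bf Proof of item 2.}
Fix $\beta>0$ and a Gibbs measure $\nu$. Choose $n_0$ so that Lemma \ref{lem:cascade} applies for $n>n_0$ and $\sum_{n>n_0}\delta_n\le1/3$. This choice does not depend on $s(0)$. Each $G_N$ is a nonempty cylinder event, so $\nu(G_N)>0$. For $N>n_0$,
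$$\nu(G_{n_0}^c\,|\,G_N)\le\sum_{n=n_0+1}^N\nu(G_{n-1}^c\cap G_n\,|\,G_N)\le\tfrac13 .$$
For fixed $\Lambda\Subset\Z$ and large $N$, the event $G_N$ does not depend on the spins in $\Lambda$, so $\nu(\,\cdot\,|\,G_N)$ has the conditional laws $\mu^\zeta_\Lambda$. As these are continuous in $\zeta$, every weak limit point as $N\to\infty$ is a Gibbs measure. It gives probability at least $2/3$ to $G_{n_0}$.

Carry out this construction with $s(0)=1$ and with $s(0)=-1$. Following the registers with $l=0$, we find at every level an active register whose two signs are opposite. The two versions of $G_{n_0}$ are therefore disjoint, and the two Gibbs measures are different.
\hfill$\bullet$

\section{Final discussion}

Theorem \ref{theo:gap} also gives exact sampling in finite volume for general interactions, by the method of G\"obel, Liu, Manurangsi and Pappik (2024). Suppose that $|V|=n$, that $\|\Phi\|\le r<1$, and that the one-site terms are bounded by a constant. The discrete time heat bath kernel $K$ has nonnegative spectrum and gap at least $(1-r)/n$, and $\min_\sigma\mu(\sigma)\ge e^{-O(n)}$. For any fixed $b$, we therefore have $K^t(\sigma,\cdot)\le(1+e^{-bn})\mu$ for some $t=O(n^2)$. With probability $(1+e^{-bn})^{-1}$, output the state of the chain at time $t$. Otherwise sample from the residual law by exhaustive computation, at cost $e^{O(n)}$. For large $b$, this produces an exact sample at an expected cost of $O(n^2)$ one-site updates, whatever the sizes of the sets $B$.

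The threshold $1$ in Theorem \ref{theo:gap} is within a factor two of the best possible, since the Curie--Weiss model is critical at $\|\Phi\|=2$ in the large volume limit. Theorems \ref{theo:main} and \ref{theo:half} show that the two notions of uniqueness are governed by different powers of $|B|$, namely $0$ and $1/2$. By \eqref{allgibbs}, when $\|\Phi\|<1$ any additional Gibbs measure can be coupled with $\mu^\Phi$ on a large cube so that they differ on a vanishing proportion of the sites.

Two questions remain open. First, we have proved that $\mu^\Phi$ is a factor of an i.i.d.\ field whenever $\|\Phi\|<1$, but we have constructed a finitary coding only in the setting of Theorem \ref{theo:perfect}. By Theorem \ref{theo:half}, a finitary coding in the general case could not come from a procedure which forgets every boundary condition. Second, we do not know whether \eqref{poincare} has an analogue for entropy with a constant depending only on $r$. This would give mixing of the Glauber dynamics in $O(n\log n)$ updates for bounded one-site terms.

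\section*{References}
\begin{description}\small\setlength{\itemsep}{0pt}
\item Anand, K., Jerrum, M. (2022). Perfect sampling in infinite spin systems via strong spatial mixing. {\it SIAM J. Comput.} 51; arXiv:2106.15992.
\item Barvinok, A. (2024). On the zeros of partition functions with multi-spin interactions. arXiv:2406.04179.
\item van den Berg, J., Steif, J. E. (1999). On the existence and nonexistence of finitary codings for a class of random fields. {\it Ann. Probab.} 27.
\item Blanca, A., Caputo, P., Sinclair, A., Vigoda, E. (2019). Spatial mixing and nonlocal Markov chains. {\it Random Structures Algorithms} 55.
\item Bramson, M., Kalikow, S. (1993). Nonuniqueness in $g$-functions. {\it Israel J. Math.} 84.
\item De Santis, E., Lissandrelli, A. (2012). Developments in perfect simulation of Gibbs measures through a new result for the extinction of Galton-Watson-like processes. {\it J. Stat. Phys.} 147; arXiv:1107.1680.
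\item Dobrushin, R. L. (1968). The description of a random field by means of conditional probabilities and conditions of its regularity. {\it Theory Probab. Appl.} 13.
\item Dobrushin, R. L., Martirosyan, M. R. (1988). Possibility of high-temperature phase transitions due to the many-particle nature of the potential. {\it Theoret. Math. Phys.} 75.
\item Edwards, R. G., Sokal, A. D. (1988). Generalization of the Fortuin-Kasteleyn-Swendsen-Wang representation and Monte Carlo algorithm. {\it Phys. Rev. D} 38.
\item van Enter, A. C. D., Fern\'andez, R. (1989). A remark on different norms and analyticity for many-particle interactions. {\it J. Stat. Phys.} 56.
\item van Enter, A. C. D., Fern\'andez, R., Sokal, A. D. (1993). Regularity properties and pathologies of position-space renormalization-group transformations: scope and limitations of Gibbsian theory. {\it J. Stat. Phys.} 72.
\item Gallavotti, G., Miracle-Sol\'e, S. (1968). Correlation functions of a lattice system. {\it Comm. Math. Phys.} 7.
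\item Galves, A., L\"ocherbach, E., Orlandi, E. (2010). Perfect simulation of infinite range Gibbs measures and coupling with their finite range approximations. {\it J. Stat. Phys.} 138; arXiv:0904.1845.
\item Georgii, H.-O. (1988). {\it Gibbs Measures and Phase Transitions.} De Gruyter.
\item G\"obel, A., Liu, J., Manurangsi, P., Pappik, M. (2024). Perfect sampling from rapid mixing. arXiv preprint.
\item Harel, M., Spinka, Y. (2022). Finitary codings for the random-cluster model and other infinite-range monotone models. {\it Electron. J. Probab.} 27; arXiv:1808.02333.
\item Holley, R. A., Stroock, D. W. (1976). Applications of the stochastic Ising model to the Gibbs states. {\it Comm. Math. Phys.} 48.
\item Israel, R. B. (1976). High-temperature analyticity in classical lattice systems. {\it Comm. Math. Phys.} 50.
\item Kalikow, S. (1990). Random Markov processes and uniform martingales. {\it Israel J. Math.} 71.
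\item Nguyen, H. N., Onak, K. (2008). Constant-time approximation algorithms via local improvements. {\it Proc. 49th IEEE FOCS.}
\item Ornstein, D. S., Weiss, B. (1987). Entropy and isomorphism theorems for actions of amenable groups. {\it J. Analyse Math.} 48.
\item Spinka, Y. (2020). Finitary codings for spatial mixing Markov random fields. {\it Ann. Probab.} 48; arXiv:1803.10578.
\end{description}

\end{document}
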